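\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Omb}{\overline{\Omega}}

\begin{document}
\title[Uniqueness of the infinity ground state]{Uniqueness of the infinity ground state of a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study infinity ground states, the positive solutions of the eigenvalue problem obtained from the $p$-Laplacian as $p\to\infty$. We prove that a bounded convex domain of $\R^n$ has exactly one ground state, up to a constant factor. This settles the convex case of the simplicity problem of Juutinen, Lindqvist and Manfredi, which was left open by the nonconvex counterexample of Hynd, Smart and Yu. The proof rests on a maximum principle valid in every bounded domain: the supremum of the ratio of two ground states can be computed on their common critical points. We deduce that, in a convex domain, the whole family of first eigenfunctions of the $p$-Laplacian converges, and so does the inverse iteration. The uniqueness results also hold for the principal eigenfunction of the normalized infinity Laplacian, the operator of tug-of-war games.
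\end{abstract}
\maketitle

\section{Introduction}
Eigenvectors of order preserving homogeneous maps on cones describe the long run behavior of many nonlinear models, among them population dynamics, matrix scaling, optimal control and zero-sum games, see~\cite{Nus88,LN12}. Principal eigenfunctions of homogeneous elliptic operators are eigenvectors of this kind. In all these settings, one wants to know whether the positive eigenvector is unique up to a factor, and whether the iterates of the map converge to it.

Nussbaum~\cite{Nus88} answered these questions for differentiable maps in terms of the derivative at one eigenvector. For convex maps in finite dimension, Akian and Gaubert~\cite{AG03} showed that eigenvectors are determined by their values on a set of critical nodes. Akian, Gaubert and Nussbaum~\cite{AGN16} reached the nonsmooth and nonconvex maps of two player games: uniqueness follows from the same property of the semidifferential, under a Fredholm-type condition. They illustrated this on a tug-of-war game played on a finite graph.

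When tug-of-war is played in a bounded domain $\Omega\subset\R^n$, it leads to the infinity Laplacian $\Delta_\infty u=\langle D^2u\,Du,Du\rangle$, see~\cite{Jen93,PSSW09}. Let $R$ be the inradius of $\Omega$. The best known eigenvalue problem for this operator is
\begin{equation}\tag{I}\label{I}
\min\{|Du|-\Lambda u,\,-\Delta_\infty u\}=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad \Lambda=1/R .
\end{equation}
It was obtained by Juutinen, Lindqvist and Manfredi~\cite{JLM99}, and by Fukagai, Ito and Narukawa~\cite{FIN99}, as the limit of the eigenvalue problem for the $p$-Laplacian. Its positive viscosity solutions are the \emph{infinity ground states}. They are the positive eigenvectors of the order preserving homogeneous map $T$ which sends $g$ to the solution of $\min\{|Du|-g,-\Delta_\infty u\}=0$ vanishing on $\partial\Omega$. A second problem, studied by Juutinen~\cite{Juu07}, involves the normalized operator $\Delta_\infty^Nu=|Du|^{-2}\Delta_\infty u$:
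\begin{equation}\tag{II}\label{II}
-\Delta_\infty^Nu=\lambda u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad \lambda=(\pi/2R)^2 .
\end{equation}

The question whether the ground state is unique up to a factor was raised in~\cite{JLM99}, where a comparison principle was proved in subdomains compactly contained in $\Omega$. Yu~\cite{Yu07} proved uniqueness in a class of domains, including balls and stadiums, where the ground state is the distance to the boundary. Hynd, Smart and Yu~\cite{HSY13} then found a dumbbell with two nonproportional ground states, and asked whether uniqueness holds in convex domains. Later work on convex domains, such as~\cite{CF19,LL23}, concerns the \emph{variational} ground states, that is, the subsequential limits of $p$-eigenfunctions. To our knowledge, the convex case has remained open for both~\eqref{I} and~\eqref{II}. The abstract criteria recalled above do not decide it, since the required properties of the semidifferential of $T$ are not known.

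We prove that the answer is positive, for both problems and in every dimension. As in~\cite{AGN16}, a global uniqueness statement is reduced to first order information at one eigenvector. Here this information bears on the eigenfunction itself, rather than on the map.

The two main statements are Theorems~\ref{th-max} and~\ref{th-convex}. The first one holds in an arbitrary bounded domain. It says that the supremum of the ratio of a subsolution to a supersolution can be computed on their common critical points, which thus play the part of the critical nodes of~\cite{AG03}. The second one gives uniqueness in convex domains, and more generally in domains that are star-shaped with respect to a largest inscribed ball. In these domains every ground state is therefore variational, and the $p$-eigenfunctions converge without extraction of a subsequence (Corollary~\ref{cor-p}). The normalized iterates of $T$ converge as well (Theorem~\ref{th-iter}).

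The proof is guided by the idea that the steep parts of a solution are determined before the flat ones. This idea underlies Jensen's auxiliary equations~\cite{Jen93}, the algorithm of Lazarus, Loeb, Propp, Stromquist and Ullman for Richman games~\cite{LLPSU99}, and the patching argument of Crandall, Gunnarsson and Wang~\cite{CGW07}. We implement it with the finite difference technique of Armstrong and Smart~\cite{AS10,AS12}. What is specific to the eigenvalue problem is that large values force large slopes. A bound on the ratio where the subsolution is large therefore propagates to the steep region, and a blow-up argument then pushes it down to lower levels.

In \S\ref{sec-prelim} we collect the properties of sub- and supersolutions that we need. The maximum principle is proved in \S\ref{sec-max} and applied to convex domains in \S\ref{sec-convex}. The convergence results are in \S\ref{sec-conv}, and \S\ref{sec-ex} contains examples.

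\section{Preliminary results about sub- and supersolutions}\label{sec-prelim}
\subsection{The two eigenvalue problems}
Throughout, $\Omega$ is a bounded connected open subset of $\R^n$, and $B(x,r)$ is the \emph{closed} ball with center $x$ and radius $r$. We write $d$ for the distance to $\R^n\setminus\Omega$, so that $R=\max d$. The set $H=\{d=R\}$ is the \emph{high ridge}. An \emph{inball} is an open ball of radius $R$ contained in $\Omega$.

We dilate $\Omega$ so that the eigenvalue equals $1$, and treat the two problems together by setting
\begin{align*}
R&=1, & \kappa&=0, & \psi(t)&=t && \text{in case~\eqref{I}},\\
R&=\pi/2, & \kappa&=1, & \psi(t)&=\sin t && \text{in case~\eqref{II}}.
\end{align*}
In both cases $\psi''=-\kappa\psi$, and $\psi$ is an increasing bijection from $[0,R]$ to $[0,1]$.

Let $\phi$ be of class $C^2$ near $x$. A unit vector $e$ is \emph{admissible} if $e=D\phi(x)/|D\phi(x)|$, or if $D\phi(x)=0$. We use the usual viscosity definitions~\cite{CIL92}, with the sign and boundary conditions built in.

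A \emph{subsolution} is a nonnegative function $u\in C(\Omb)$, vanishing on $\partial\Omega$, with the following property. Whenever $\phi$ touches $u$ from above at $x\in\Omega$, either $\langle D^2\phi(x)e,e\rangle\geq-\kappa u(x)$ for some admissible $e$, or we are in case~\eqref{I} and $|D\phi(x)|\leq u(x)$.

A \emph{supersolution} is a function $v\in C(\Omb)$, positive in $\Omega$, with the following property. Whenever $\phi$ touches $v$ from below at $x\in\Omega$, we have $\langle D^2\phi(x)e,e\rangle\leq-\kappa v(x)$ for some admissible $e$, and in case~\eqref{I} we also have $|D\phi(x)|\geq v(x)$.

An \emph{eigenfunction} is a function that is both a subsolution and a supersolution. Both classes are invariant under multiplication by positive constants.

The \emph{ascending} and \emph{descending slopes} of a function $w$ at $x\in\Omega$ are
\[
S^\pm w(x)=\limsup_{y\to x}\frac{\max\{\pm(w(y)-w(x)),0\}}{|y-x|}.
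\]
The \emph{critical set} of $w$ is
\[
Z(w)=\{x\in\Omega\mid w(x)>0,\ S^+w(x)=0\}.
\]
If $w$ is semidifferentiable at $x$, the condition $S^+w(x)=0$ means that its semidifferential is nonpositive. Finally, the \emph{amplitude} of a supersolution $v$ is
\[
A_v=S^-v\ \text{ in case~\eqref{I}},\qquad A_v=\big(v^2+(S^-v)^2\big)^{1/2}\ \text{ in case~\eqref{II}}.
\]

\subsection{Comparison with radial functions}
The next two lemmas are variants of the comparison with cones of Crandall, Evans and Gariepy~\cite{CEG01}.

\begin{lemma}\label{lem-sub}
Let $u$ be a subsolution, $x\in\Omb$, $r>0$ and $K=B(x,r)\cap\Omb$. Let $h$ satisfy $h''=-\kappa h$, $h(0)\geq u(x)$, $h(r)\geq\max_Ku$, and $h'>0$ on $[0,r]$. In case~\eqref{I}, assume also that $h'\geq\max_Ku$. Then $u(y)\leq h(|y-x|)$ for all $y\in K$.
\end{lemma}
\begin{proof}
For small $\eta>0$, let $g(s)=\eta+(1+\eta)s-\eta^2s^2$ and $\phi(y)=h(g(|y-x|))$. On $[0,r]$ we have $g(s)>s$, $g'\geq1$ and $g''<0$, so that $\phi>0$ on $K$. Suppose that $k=\max_Ku/\phi>1$. The maximum is attained at some $y\in\Omega$ with $0<|y-x|<r$, and $k\phi$ touches $u$ from above at $y$. Its gradient there is radial and nonzero, with norm greater than $u(y)$ in case~\eqref{I}. Its radial second derivative is $k(h''g'^2+h'g'')<-\kappa u(y)$. This contradicts the definition of a subsolution. Hence $u\leq\phi$, and we let $\eta\to0$.
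\end{proof}

\begin{corollary}\label{cor-lip}
Let $u$ be a subsolution and $M=\max u>0$. Then $u$ is $M$-Lipschitz and $u\leq M\psi(d)$. In particular, $u$ attains its maximum only on $H$.
\end{corollary}
\begin{proof}
Let $M'>M$ and $w=\psi^{-1}(u/M')$. If $u(x)<M$, we apply Lemma~\ref{lem-sub} to $h(s)=M'\psi(w(x)+s)$, with $r$ the first point where $h(r)=M$. We get $w(y)\leq w(x)+|y-x|$ for $y\in K$. This inequality is obvious for $y\notin K$, and also when $u(x)=M$. So $w$ is $1$-Lipschitz, and $w\leq d$ since $w$ vanishes on $\partial\Omega$. We let $M'\to M$.
\end{proof}

\begin{lemma}\label{lem-super}
Let $v$ be a supersolution, $x\in\Omega$, and $m(r)=\min_{B(x,r)}v$ for $0\leq r<d(x)$.
\begin{enumerate}
\renewcommand{\theenumi}{\rm(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\item\label{s1} The function $m$ is concave, with $m'(0)=-S^-v(x)$. The Lipschitz constant of $v$ on $B(x,r)$ is finite and tends to $S^-v(x)$ as $r\to0$. In particular $S^+v\leq S^-v$. For $r>0$, the value $m(r)$ is attained at some $z$ with $|z-x|=r$, and then $S^-v(z)\geq-m'(r^-)\geq S^-v(x)$.
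\item\label{s2} We have $A_v(x)\geq v(x)$.
\item\label{s3} If $0<r<d(x)$, $h''=-\kappa h$, $h(0)=v(x)$ and $h(r)=m(r)$, then $v(y)\geq h(|y-x|)$ on $B(x,r)$. Hence $m\geq h$ on $[0,r]$.
\item\label{s4} Let $t\in(0,R]$ be defined by $v(x)=A_v(x)\psi(t)$. Then $m(r)\leq A_v(x)\psi(t-r)$ for $r<d(x)$, and $t\geq d(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{s1}: In both cases $v$ is infinity superharmonic, and these properties are classical consequences of comparison with cones~\cite{CEG01}. For the last one, observe that the values of $v$ on the segment $[x,z]$ give $S^+v(z)\geq-m'(r^-)$.

\ref{s2}: This is clear in case~\eqref{II}. In case~\eqref{I}, fix a small $r$. For large $C$, the function $v+C|\cdot-x|^2$ attains its minimum over $B(x,r)$ at an interior point $y$. So $v$ is touched from below at $y$ by a smooth function. The norm of its gradient is at least $v(y)$, and at most the Lipschitz constant of $v$ on $B(x,r)$. We let $r\to0$ and use~\ref{s1}.

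\ref{s3}: For small $\eta>0$, let $h_\eta$ solve $h_\eta''=(\eta-\kappa)h_\eta$ with the same values as $h$ at $0$ and $r$. It is positive on $[0,r]$, because $r<R$. Suppose that the maximum $k$ of $h_\eta(|\cdot-x|)/v$ on $B(x,r)$ exceeds $1$. Then $\phi=h_\eta(|\cdot-x|)/k$ touches $v$ from below at some $y$ with $0<|y-x|<r$. Its radial second derivative at $y$ is $(\eta-\kappa)v(y)>-\kappa v(y)$, so we must have $D\phi(y)=0$. This is impossible in case~\eqref{I}. In case~\eqref{II}, the nonradial eigenvalues of $D^2\phi(y)$ then vanish, so all its eigenvalues exceed $-v(y)$, which is impossible too. We let $\eta\to0$.

\ref{s4}: Let $h$ be as in~\ref{s3}, so that $h'(0)\leq m'(0)=-S^-v(x)$. The function $\tilde h=A_v(x)\psi(t-\cdot)$ solves the same equation as $h$, with $\tilde h(0)=h(0)$ and $\tilde h'(0)=-S^-v(x)$. Thus $\tilde h-h$ is a nonnegative multiple of $\psi$, and $m(r)=h(r)\leq\tilde h(r)$. Since $m(r)>0$ for all $r<d(x)$, we get $t\geq d(x)$.
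\end{proof}

We shall also use the strong minimum principle: a nonnegative infinity superharmonic function on $\Omega$ is either positive or identically zero. It follows from the same comparison with cones.

\subsection{The high ridge and the maximal eigenfunction}
\begin{lemma}\label{lem-ridge}
A supersolution is constant along every rectifiable curve contained in $H$.
\end{lemma}
\begin{proof}
Let $v$ be a supersolution and $x\in H$. In Lemma~\ref{lem-super},\ref{s4} we have $t=R$, so $m(r)\leq v(x)\psi(R-r)$. Letting $r\to R$ in~\ref{s3}, we obtain
\begin{equation}\label{e-inball}
v(y)\geq v(x)\psi(R-|y-x|)\qquad\text{for } x\in H,\ |y-x|<R .
\end{equation}
Hence $m(r)=v(x)\psi(R-r)$. Choose $z$ with $|z-x|=R/2$ and $v(z)=v(x)\psi(R/2)$. By~\ref{s1}, $S^-v(z)\geq v(x)\psi'(R/2)$, and so $A_v(z)\geq v(x)$. By~\ref{s4}, $v(z)\geq A_v(z)\psi(d(z))$. Therefore $d(z)\leq R/2$, and $|z-x'|\geq R/2$ for all $x'\in H$.

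Now let $\tau\mapsto x(\tau)$ be a Lipschitz curve in $H$. The function $a(\tau)=v(x(\tau))$ is Lipschitz. Let $\tau_0$ be an interior parameter at which the curve and $a$ are both differentiable, and let $z$ be associated to $x(\tau_0)$ as above. The function $|z-x(\tau)|$ has a minimum at $\tau_0$, so its derivative vanishes there. By~\eqref{e-inball} with $y=z$, the function $a(\tau)\psi(R-|z-x(\tau)|)$ has a local maximum at $\tau_0$. It follows that $a'(\tau_0)=0$. Thus $a$ is constant.
\end{proof}

Eigenfunctions are known to exist~\cite{JLM99,Juu07}. We need a particular one. Let $\mathcal S$ be the set of subsolutions bounded by $1$.

\begin{proposition}\label{prop-exist}
The function $\varphi=\sup\mathcal S$ is an eigenfunction, and $\max\varphi=1$.
\end{proposition}
\begin{proof}
The elements of $\mathcal S$ are $1$-Lipschitz, so their supremum belongs to $\mathcal S$, by the stability of viscosity subsolutions. For $x_0\in H$, the function $\psi(\max\{R-|\cdot-x_0|,0\})$ belongs to $\mathcal S$. Hence $\max\varphi=1$.

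At a point where $\varphi<1$, the supersolution inequalities hold by the bump construction of Perron's method~\cite[\S4]{CIL92}. Suppose that $\phi$ touches $\varphi$ from below at a point $x$ where $\varphi(x)=1$. Then $D\phi(x)=0$ and $x\in H$. Let $e$ be a unit vector such that $x+Re\in\partial\Omega$. Corollary~\ref{cor-lip} gives $\phi(x+se)\leq\psi(R-s)$ for small $s>0$. In case~\eqref{I} this is impossible. In case~\eqref{II} it gives $\langle D^2\phi(x)e,e\rangle\leq-1$, as required. Finally, $\varphi>0$ in $\Omega$ by the strong minimum principle.
\end{proof}

\section{A general maximum principle for the ratio}\label{sec-max}
\subsection{Uniqueness from the critical set}
No assumption on the shape or on the regularity of $\Omega$ is made in this section.

\begin{theorem}\label{th-max}
Let $u\not\equiv0$ be a subsolution and let $v$ be a supersolution, of~\eqref{I} or of~\eqref{II}. Then $Z(u)\cap Z(v)$ is nonempty, and
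\[
\sup_\Omega\frac uv=\sup_{Z(u)\cap Z(v)}\frac uv .
\]
\end{theorem}

In particular, the Hilbert projective distance between two eigenfunctions, finite or not, equals the distance between their restrictions to their common critical points. This yields a uniqueness test which involves a single eigenfunction.

\begin{corollary}\label{cor-test}
Let $w$ be an eigenfunction. Every eigenfunction that is proportional to $w$ on $Z(w)$ is proportional to $w$ on $\Omega$. If any two points of $Z(w)$ can be joined by a rectifiable curve in $H$, for instance if $Z(w)$ is a single point, then every eigenfunction is a multiple of $w$.
\end{corollary}
\begin{proof}
Given an eigenfunction $v$, we apply Theorem~\ref{th-max} to the pairs $(v,w)$ and $(w,v)$. The last assertion then follows from Lemma~\ref{lem-ridge}.
\end{proof}

\subsection{Comparison in the steep region}
The first step in the proof of Theorem~\ref{th-max} transfers an inequality from the set where $u$ is large to the set where $v$ has a large amplitude. Taking maxima and minima over small balls in order to get finite difference inequalities is the method of~\cite{AS10}.

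\begin{lemma}\label{lem-steep}
Let $u$ be a subsolution, $v$ a supersolution, and $c>0$. If $u\leq v$ on $\{u\geq c\}$, then $u\leq v$ on $\{x\in\Omega\mid A_v(x)>c\}$.
\end{lemma}
\begin{proof}
Let $A_v(\bar x)>c$. We may assume that $u(\bar x)<c$ and $v(\bar x)<c$, since otherwise there is nothing to prove. Fix $c'$ with $c<c'<A_v(\bar x)$, and let $\theta(t)=\psi^{-1}(\min\{t/c',1\})$. For small $\eps>0$, define on the compact set $X=\{d\geq\eps\}$ the continuous functions
\[
U(x)=\max_{B(x,\eps)}u,\qquad V(x)=\min_{B(x,\eps)}v,\qquad f=\theta(U),\qquad g=\theta(V).
\]
Consider the open set $G=\{d>2\eps,\ U<c,\ V<c\}$. Below, $o(1)$ tends to $0$ with $\eps$, uniformly in $x$. We have
\begin{equation}\label{e-outside}
f-g\leq o(1)\quad\text{on } X\setminus G .
\end{equation}
Indeed, if $d\leq2\eps$ then $U=o(1)$. If $U\geq c$, then $U\leq V+o(1)$ by the hypothesis and the uniform continuity of $v$. If $V\geq c>U$, then $f<g$.

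For $x\in G$ and a continuous function $w$ on $X$, let $w^+(x)$ and $w^-(x)$ be the maximum and the minimum of $w$ on $B(x,\eps)$. We set $\delta^+w=w^+-w$ and $\delta^-w=w-w^-$. On $G$, the quantities $\delta^\pm f$ and $\delta^\pm g$ are $o(1)$, and $U^+,V^+<c'$ when $\eps$ is small.

\smallskip\noindent\emph{Step 1: finite difference inequalities.}
Let $\gamma=\cos(\kappa\eps)$, so that every solution of $h''=-\kappa h$ satisfies $h(0)+h(2\eps)=2\gamma h(\eps)$. Fix $x\in G$, and let $m$ be as in Lemma~\ref{lem-super}. We have $V^+(x)\leq m(0)$, $V(x)=m(\eps)$ and $V^-(x)=m(2\eps)$. By Lemma~\ref{lem-super},\ref{s3},
\begin{equation}\label{e-V}
V^++V^-\leq2\gamma V\quad\text{on }G .
\end{equation}
We claim that, for small $\eps$,
\begin{equation}\label{e-U}
U^++U^-\geq2\gamma U\quad\text{at every point of $G$ where }\delta^-f\geq\eps .
\end{equation}
Let $x$ be such a point and $M(r)=\max_{B(x,r)}u$. Then $U^-(x)\geq M(0)$, $U(x)=M(\eps)$ and $U^+(x)=M(2\eps)$. Hence
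\[
M(\eps)-M(0)\geq c'\psi'(\theta(c))\,\eps .
\]
Let $h$ solve $h''=-\kappa h$ with $h(0)=M(0)$ and $h(2\eps)=M(2\eps)$. It suffices to show that $M(\eps)\leq h(\eps)$.

In case~\eqref{II}, the mean slope of $h$ on $[0,2\eps]$ is bounded below by a positive constant, and $h''$ is bounded. So $h'>0$ on this interval, and Lemma~\ref{lem-sub} applies to $h$. In case~\eqref{I}, $h'$ is a constant. We apply Lemma~\ref{lem-sub} to the affine function with slope $P=\max\{h',M(2\eps)\}$, and get $M(\eps)\leq M(0)+P\eps$. Thus $P\geq c'>M(2\eps)$, so that $P=h'$. This proves~\eqref{e-U}.

\smallskip\noindent\emph{Step 2: change of variable.}
For $t\in[0,\theta(c)]$ and small $s\geq0$, define $N(t,s)$ by
\[
\psi(t+N(t,s))+\psi(t-s)=2\gamma\psi(t),\qquad |t+N(t,s)|<R .
\]
This is possible when $\eps$ and $s$ are small, because $\theta(c)<R$. Then~\eqref{e-V} and~\eqref{e-U} become, on $G$,
\begin{equation}\label{e-N}
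\delta^+g\leq N(g,\delta^-g),\qquad\qquad \delta^-f\geq\eps\ \Longrightarrow\ \delta^+f\geq N(f,\delta^-f).
\end{equation}
The function $N$ is strictly increasing in $s$, and $N(t,\eps)=\eps$.

Moreover, $N$ is nondecreasing in $t$ when $s\geq\eps$. In case~\eqref{I} this is clear, since $N(t,s)=s$. In case~\eqref{II}, the numbers $\zeta_1=e^{i(t+N)}+e^{i(t-s)}$ and $\zeta_2=2\gamma e^{it}$ have the same imaginary part. Since $N,s\geq\eps$, we have $|\zeta_1|=2\cos((N+s)/2)\leq|\zeta_2|$. As $\operatorname{Re}\zeta_2>0$, differentiating the definition of $N$ gives
\[
\cos(t+N)\,\partial_tN=\operatorname{Re}\zeta_2-\operatorname{Re}\zeta_1\geq0 .
\]

Let $E=\{x\in G\mid\delta^-g(x)\geq\eps\}$. By~\eqref{e-N},
\begin{equation}\label{e-flat}
\delta^+g<\eps\quad\text{on }G\setminus E .
\end{equation}

\smallskip\noindent\emph{Step 3: a discrete maximum principle.}
The set $F=E\cup(X\setminus G)$ is compact. Let $\mu=\max_F(f-g)$. We claim that
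\begin{equation}\label{e-dmp}
\mu\leq\max\Big\{0,\max_{X\setminus G}(f-g)\Big\}.
\end{equation}
Assume the contrary. Among the points of $F$ where $f-g=\mu$, choose $x_0$ at which $f$ is largest. Then $x_0\in E$ and $f(x_0)>g(x_0)$.

Let $y$ minimize $g$ on $B(x_0,\eps)$. Since $g(x_0)-g(y)\geq\eps$, it follows from~\eqref{e-flat} that $y\in F$. Hence $f(y)-g(y)\leq\mu$, and
\[
\delta^-f(x_0)\geq f(x_0)-f(y)\geq g(x_0)-g(y)=\delta^-g(x_0)\geq\eps .
\]
By~\eqref{e-N} and the monotonicity of $N$ in both variables,
\begin{equation}\label{e-first}
\delta^+f(x_0)\geq N\big(f(x_0),\delta^-f(x_0)\big)\geq N\big(g(x_0),\delta^-g(x_0)\big)\geq\delta^+g(x_0).
\end{equation}

As long as $x_j\in G$, let $x_{j+1}$ maximize $f$ on $B(x_j,\eps)$. If $\delta^-f(x_j)\geq\eps$, then $f(x_{j+1})-f(x_j)\geq\eps$ by~\eqref{e-N}, and so $\delta^-f(x_{j+1})\geq\eps$ when $x_{j+1}\in G$. By induction, $f$ increases by at least $\eps$ at each step, and the sequence eventually leaves $G$. Let $k\geq1$ be the first index such that $x_k\in F$.

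The function $f-g$ does not decrease from $x_0$ to $x_1$, by~\eqref{e-first}. It increases from $x_j$ to $x_{j+1}$ for $1\leq j<k$, by~\eqref{e-flat}. Thus $(f-g)(x_k)\geq\mu$ and $f(x_k)>f(x_0)$. This contradicts the choice of $x_0$, and proves~\eqref{e-dmp}.

\smallskip\noindent\emph{Step 4: conclusion.}
For small $\eps$ we have $\bar x\in G$. By Lemma~\ref{lem-super},\ref{s1}, $\delta^-V(\bar x)=\eps S^-v(\bar x)+o(\eps)$. Therefore
\[
\lim_{\eps\to0}\frac{\delta^-g(\bar x)}{\eps}=\frac{S^-v(\bar x)}{c'\psi'(\theta(v(\bar x)))} .
\]
The denominator is $c'$ in case~\eqref{I}, and $(c'^2-v(\bar x)^2)^{1/2}$ in case~\eqref{II}. Since $A_v(\bar x)>c'$, the limit exceeds $1$. So $\bar x\in E$ for small $\eps$. By~\eqref{e-outside} and~\eqref{e-dmp}, $f(\bar x)-g(\bar x)\leq o(1)$. In the limit we get $u(\bar x)\leq v(\bar x)$.
\end{proof}

\subsection{Proof of the maximum principle}
\begin{proof}[Proof of Theorem~\ref{th-max}]
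Let $0<c_0\leq\max u$ and $\eta>0$. Let $x_*$ maximize $e^{\eta u}u/v$ on the compact set $\{u\geq c_0\}\subset\Omega$. We shall show that $x_*\in Z(u)\cap Z(v)$. This gives
\[
\max_{\{u\geq c_0\}}\frac uv\leq e^{\eta\max u}\sup_{Z(u)\cap Z(v)}\frac uv ,
\]
and the theorem follows by letting $\eta$ and $c_0$ tend to $0$.

\smallskip\noindent\emph{Step 1: a strict inequality at larger amplitudes.}
Multiplying $v$ by a constant, we may assume that $u(x_*)=v(x_*)=:b$. Then $u\leq e^{-\eta(u-b)}v$ on $\{u\geq b\}$. In particular,
\begin{equation}\label{e-touch}
u\leq\max\{b,v\}\quad\text{in }\Omega .
\end{equation}
Hence $S^+u(x_*)\leq S^+v(x_*)$, and it suffices to show that $S^+v(x_*)=0$.

For $\delta>0$, Lemma~\ref{lem-steep} applies to the supersolution $e^{-\eta\delta}v$ with $c=b+\delta$. It gives $u\leq e^{-\eta\delta}v$ on the set where $A_v>e^{\eta\delta}(b+\delta)$. Since $e^{\eta\delta}(b+\delta)=b+O(\delta)$, there are constants $k,\tau_0>0$ such that
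\begin{equation}\label{e-gain}
0<\tau\leq\tau_0,\quad A_v(z)\geq b+\tau\quad\Longrightarrow\quad u(z)\leq(1-k\tau)v(z).
\end{equation}
Taking $z=x_*$ and using Lemma~\ref{lem-super},\ref{s2}, we see that $A_v(x_*)=b$.

In case~\eqref{II}, this means that $S^-v(x_*)=0$. Hence $S^+v(x_*)=0$, and the proof is complete. From now on we are in case~\eqref{I}, where $A_v=S^-v$. By Lemma~\ref{lem-super},\ref{s1}, the Lipschitz constant of $v$ on $B(x_*,r)$ tends to $b$ as $r\to0$.

\smallskip\noindent\emph{Step 2: a lower bound for $u$ near $x_*$.}
We claim that
\begin{equation}\label{e-lower}
u(z)\geq b-(b+o(1))\,|z-x_*|\quad\text{as }z\to x_* .
\end{equation}
Fix a small $r>0$. For $z$ close to $x_*$, let
\[
M_z=\max_{B(z,r)}u,\qquad P_z=\max\{M_z,\ (M_z-u(z))/r\}.
\]
Lemma~\ref{lem-sub}, applied at $z$, gives $b\leq u(z)+P_z|z-x_*|$. The number $P_z$ tends to $P_{x_*}$ as $z\to x_*$. By~\eqref{e-touch}, $b\leq M_{x_*}\leq b+(b+o(1))r$ as $r\to0$, so that $P_{x_*}\to b$. This proves~\eqref{e-lower}.

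\smallskip\noindent\emph{Step 3: blow-up of $v$.}
Suppose that $s=S^+v(x_*)>0$. Choose $r_j\to0^+$ and unit vectors $e_j\to e$ such that $(v(x_*+r_je_j)-b)/r_j\to s$. After extraction of a subsequence, the functions $\xi\mapsto(v(x_*+r_j\xi)-b)/r_j$ converge locally uniformly to a $b$-Lipschitz function $w$ on $\R^n$. It satisfies
\begin{equation}\label{e-w}
w(0)=0,\qquad w(e)=s,\qquad w(\xi)\leq s|\xi|\quad\text{for all }\xi .
\end{equation}

Fix $\xi\in\R^n$ and $L>0$, and let $y_j=x_*+r_j\xi$. By Lemma~\ref{lem-super},\ref{s1} and~\ref{s2}, there is a unit vector $\omega_j$ such that the point $z_j=y_j-Lr_j\omega_j$ satisfies
\begin{equation}\label{e-zj}
v(z_j)\leq v(y_j)-Lr_jv(y_j),\qquad A_v(z_j)\geq v(y_j)=b+r_j(w(\xi)+o(1)).
\end{equation}
Let $\omega^L$ be a limit point of $\omega_j$, and let $\omega$ be a limit point of $\omega^L$ as $L\to\infty$. The first inequality in~\eqref{e-zj} gives
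\begin{equation}\label{e-down}
w(\xi-L\omega^L)\leq w(\xi)-bL .
\end{equation}
As $w$ is $b$-Lipschitz, we have $w(\xi')\leq w(\xi)+b(|\xi'-\xi+L\omega^L|-L)$ for all $\xi'$. Letting $L\to\infty$, we obtain
\begin{equation}\label{e-supergrad}
w(\xi')\leq w(\xi)+b\langle\omega,\xi'-\xi\rangle\quad\text{for all }\xi'\in\R^n .
\end{equation}
Since such a vector $\omega$ exists for every $\xi$, the function $w$ is concave. Together with~\eqref{e-w}, this implies that $w(te)=ts$ for $0\leq t\leq1$.

\smallskip\noindent\emph{Step 4: contradiction.}
We now take $\xi=e/2$ in the construction of Step~3. Applying~\eqref{e-supergrad} with $\xi'=0$ and with $\xi'=e$, we find
\begin{equation}\label{e-euler}
b\langle\omega,\xi\rangle=w(\xi)=s/2 .
\end{equation}
By~\eqref{e-zj}, we have $A_v(z_j)\geq b+r_js/4$ for large $j$. So~\eqref{e-gain} and~\eqref{e-lower} give
\[
b-(b+o(1))\,|z_j-x_*|\leq u(z_j)\leq(1-kr_js/4)\,v(z_j).
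\]
We subtract $b$, divide by $r_j$, and let $j\to\infty$ with $L$ fixed. Using~\eqref{e-down}, we get
\[
\frac{kbs}4\leq w(\xi-L\omega^L)+b\,|\xi-L\omega^L|\leq w(\xi)+b\big(|\xi-L\omega^L|-L\big).
\]
As $L\to\infty$ along the sequence defining $\omega$, the right-hand side tends to $w(\xi)-b\langle\omega,\xi\rangle$. This is zero by~\eqref{e-euler}, a contradiction. Hence $S^+v(x_*)=0$.
\end{proof}

\begin{remark}
Steps 2 to 4 are needed in case~\eqref{I} because a point with $A_v=v$ need not be critical. It may lie on a rising crest of $v$, along which the constraint $|Dv|\geq v$ is active. The argument shows that the value at such a point is determined, to first order, by the steeper descending lines which start just above it.
\end{remark}

\section{Eigenfunctions of convex domains}\label{sec-convex}
We say that $\Omega$ is \emph{star-shaped with respect to an inball} $\mathcal B$ if $t\Omega+(1-t)\mathcal B\subset\Omega$ for all $t\in[0,1]$. Every convex domain has this property.

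\begin{theorem}[Uniqueness of the eigenfunction]\label{th-convex}
Let $\Omega\subset\R^n$ be a bounded convex domain or, more generally, a bounded domain that is star-shaped with respect to an inball. Then each of the problems~\eqref{I} and~\eqref{II} has exactly one positive solution $\varphi$ with $\max\varphi=1$. Moreover, every subsolution $u$ satisfies $u\leq(\max u)\,\varphi$. Every supersolution $v$ is equal to a constant $a$ on $H$ and satisfies $v\geq a\varphi$.
\end{theorem}

We may assume that the inball is centered at the origin. In view of Theorem~\ref{th-max}, we need to locate the critical points of the eigenfunction $\varphi$ of Proposition~\ref{prop-exist}. We use a supremal convolution, in the spirit of the convex envelope method of Alvarez, Lasry and Lions~\cite{ALL97}. The computation is elementary here because one of the two functions is explicit.

\begin{lemma}\label{lem-star}
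If $\Omega$ is star-shaped with respect to the inball centered at $0$, then $\varphi=\sup\mathcal S$ satisfies $\varphi(tx)\geq\varphi(x)^t$ for all $x\in\Omega$ and $0<t<1$.
\end{lemma}
\begin{proof}
Extend $\varphi$ by zero outside $\Omega$, let $\rho(z)=\psi(\max\{R-|z|,0\})$, and define
\[
u(x)=\max\{\varphi(y)^t\rho(z)^{1-t}\mid ty+(1-t)z=x\}.
\]
This function is continuous, takes its values in $[0,1]$, and vanishes outside $\Omega$ by the assumption on $\Omega$. Taking $z=0$ shows that $u(tx)\geq\varphi(x)^t$. It is therefore enough to prove that $u$ is a subsolution, since then $u\leq\varphi$.

At a point where $u=0$, a test function touching $u$ from above has zero gradient and a nonnegative Hessian, so the condition holds. Let $u(x)>0$, and let $e^{\phi}$ touch $u$ from above at $x$. Set $\xi=D\phi(x)$. We must show that $|\xi|\leq1$ (in case~\eqref{I} only), or that
\begin{equation}\label{e-log}
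\langle D^2\phi(x)\nu,\nu\rangle+|\xi|^2\geq-\kappa
\end{equation}
for some admissible unit vector $\nu$. Let $(y,z)$ attain the maximum defining $u(x)$, and let $\sigma=\log\rho$. For small $h,h'\in\R^n$,
\begin{equation}\label{e-conv}
t\log\varphi(y+h)+(1-t)\sigma(z+h')\leq\phi(x+th+(1-t)h'),
\end{equation}
with equality when $h=h'=0$.

If we are in case~\eqref{I} and $z=0$, taking $h=0$ gives $|\xi|\leq1$, and we are done. Otherwise $\sigma$ is smooth near $z$, and taking $h=0$ gives $D\sigma(z)=\xi$. Moreover,
\begin{equation}\label{e-sigma}
\langle D^2\sigma(z)\nu,\nu\rangle+|\xi|^2=-\kappa\quad\text{for every admissible }\nu .
\end{equation}
For $z\neq0$ this is the equation $\psi''=-\kappa\psi$. For $z=0$, in case~\eqref{II}, we have $\xi=0$ and $D^2\sigma(0)=-I$.

Now take $h=h'$ in~\eqref{e-conv}. The function
\[
\tilde\phi(y+h)=t^{-1}\big(\phi(x+h)-(1-t)\sigma(z+h)\big)
\]
touches $\log\varphi$ from above at $y$, and $D\tilde\phi(y)=\xi$. Since $\varphi$ is a subsolution, either we are in case~\eqref{I} and $|\xi|\leq1$, or $\langle D^2\tilde\phi(y)\nu,\nu\rangle+|\xi|^2\geq-\kappa$ for some admissible $\nu$. In the latter situation, \eqref{e-log} follows from~\eqref{e-sigma} and from the identity $D^2\phi(x)=tD^2\tilde\phi(y)+(1-t)D^2\sigma(z)$.
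\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-convex}]
Let $\varphi=\sup\mathcal S$. The inequality $u\leq(\max u)\varphi$ holds for every subsolution $u$, by the definition of $\varphi$.

Let $x\in\Omega$ be such that $\varphi(x)<1$. By Lemma~\ref{lem-star}, $x\neq0$ and, letting $t\to1$,
\[
S^+\varphi(x)\geq\frac{\varphi(x)\log(1/\varphi(x))}{|x|}>0 .
\]
Hence $Z(\varphi)\subset\{\varphi=1\}\subset H$, by Corollary~\ref{cor-lip}.

If $x\in H$, the open ball of radius $R$ centered at $tx$ is contained in $\Omega$ for all $t\in[0,1]$, because it is a convex combination of the inballs centered at $x$ and at $0$. So the segment $[0,x]$ lies in $H$. By Lemma~\ref{lem-ridge}, a supersolution $v$ is equal to a constant $a$ on $H$. Then $\varphi/v=1/a$ on $Z(\varphi)$, and Theorem~\ref{th-max} gives $v\geq a\varphi$ in $\Omega$.

Finally, let $v$ be an eigenfunction with $\max v=1$. Its maximum is attained on $H$, so $a=1$. We conclude that $\varphi\leq v\leq\varphi$.
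\end{proof}

\section{Convergence to the ground state}\label{sec-conv}
In this section, $\Omega$ is as in Theorem~\ref{th-convex}, and $\varphi$ is its ground state, that is, the positive solution of~\eqref{I} with maximum $1$.

Let $u_p$ be the positive first Dirichlet eigenfunction of the $p$-Laplacian in $\Omega$, normalized by $\max u_p=1$. It is shown in~\cite{JLM99} that every sequence $p_j\to\infty$ has a subsequence along which $u_{p_j}$ converges uniformly to a positive solution of~\eqref{I}. Theorem~\ref{th-convex} identifies the limit.

\begin{corollary}\label{cor-p}
The functions $u_p$ converge uniformly to $\varphi$ as $p\to\infty$. In particular, every ground state of $\Omega$ is a multiple of a variational one.
\end{corollary}

We next consider the orbits of the map $\Lambda T$ of the introduction.

\begin{theorem}[Convergence of the inverse iteration]\label{th-iter}
Let $u_0\in C(\Omb)$ be positive in $\Omega$. For $k\geq0$, let $u_{k+1}\in C(\Omb)$ be a viscosity solution of
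\[
\min\{|Du_{k+1}|-\Lambda u_k,\,-\Delta_\infty u_{k+1}\}=0\ \text{ in }\Omega,\qquad u_{k+1}=0\ \text{ on }\partial\Omega .
\]
Then $u_k$ converges uniformly to $a\varphi$, for some $a>0$.
\end{theorem}
\begin{proof}
We keep the normalization $\Lambda=R=1$. The function $u_{k+1}$ is infinity superharmonic, hence nonnegative, and it has the properties listed in Lemma~\ref{lem-super},\ref{s1}. The proof of~\ref{s2} gives $S^-u_{k+1}\geq u_k$. The concavity of $m$ gives $S^-u_{k+1}\leq u_{k+1}/d$. Hence $u_k\leq u_{k+1}$ on $H$.

The proof of Lemma~\ref{lem-sub}, applied to cones of slope $\max u_k$, shows that $u_{k+1}$ is Lipschitz with constant $\max u_k$. Since $d\leq1$, it follows that $\max u_{k+1}\leq\max u_k$. The sequence $(u_k)_{k\geq1}$ is thus uniformly Lipschitz. The pointwise limits $\overline u=\limsup u_k$ and $\underline u=\liminf u_k$ are Lipschitz and vanish on $\partial\Omega$. They coincide and are positive on $H$.

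By the stability of viscosity inequalities under half-relaxed limits~\cite[\S6]{CIL92}, $\overline u$ is a subsolution of~\eqref{I}, and $\underline u$ satisfies the supersolution inequalities. The strong minimum principle shows that $\underline u>0$ in $\Omega$. By Theorem~\ref{th-convex}, $\underline u$ is equal to a constant $a>0$ on $H$, and $\underline u\geq a\varphi$. By Corollary~\ref{cor-lip}, $\max\overline u=a$, so that $\overline u\leq a\varphi$. Hence $u_k\to a\varphi$ pointwise, and the convergence is uniform by equicontinuity.
\end{proof}

\begin{remark}
Unlike the spectral radius criterion of~\cite{AGN16}, this argument gives no rate of convergence.
\end{remark}

\section{Examples}\label{sec-ex}
Theorem~\ref{th-convex} applies to every convex polygon or polytope, and to every ellipsoid, with no regularity or symmetry assumption. Being unique, the normalized eigenfunction is invariant under all the isometries of the domain.

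The theorem also covers some nonconvex domains. Let $\mathcal B$ be the open unit disc, and let $\Omega$ be the union of the interiors of the convex hulls of $\mathcal B\cup\{(3,1/2)\}$ and of $\mathcal B\cup\{(3,-1/2)\}$. This domain lies in a strip of width $2$, so $\mathcal B$ is an inball. As a union of convex sets containing $\mathcal B$, it is star-shaped with respect to $\mathcal B$.

Corollary~\ref{cor-test} applies beyond the star-shaped case. In an annulus $\{r_0<|x|<r_0+2R\}$ of $\R^n$, with $r_0>0$ and $n\geq2$, the function $\psi(d)$ is an eigenfunction. Its critical set is the middle sphere, which is the high ridge and is connected by rectifiable arcs. So every eigenfunction is a multiple of $\psi(d)$.

Some geometric assumption is necessary, as the dumbbell of~\cite{HSY13} shows. In such a domain, Theorem~\ref{th-max} still locates the lack of uniqueness: two ground states that are not proportional already fail to be proportional on their common critical points. We do not know a purely geometric characterization of the nonconvex domains in which uniqueness holds.

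\begin{thebibliography}{LLPSU99}
\bibitem[AG03]{AG03} M.~Akian and S.~Gaubert. Spectral theorem for convex monotone homogeneous maps, and ergodic control. \emph{Nonlinear Anal.}, 52:637--679, 2003.
\bibitem[AGN16]{AGN16} M.~Akian, S.~Gaubert, and R.~Nussbaum. Uniqueness of the fixed point of nonexpansive semidifferentiable maps. \emph{Trans. Amer. Math. Soc.}, 368:1271--1320, 2016. arXiv:1201.1536.
\bibitem[ALL97]{ALL97} O.~Alvarez, J.-M. Lasry, and P.-L. Lions. Convex viscosity solutions and state constraints. \emph{J. Math. Pures Appl.}, 76:265--288, 1997.
\bibitem[AS10]{AS10} S.~N. Armstrong and C.~K. Smart. An easy proof of Jensen's theorem on the uniqueness of infinity harmonic functions. \emph{Calc. Var. Partial Differential Equations}, 37:381--384, 2010.
\bibitem[AS12]{AS12} S.~N. Armstrong and C.~K. Smart. A finite difference approach to the infinity Laplace equation and tug-of-war games. \emph{Trans. Amer. Math. Soc.}, 364:595--636, 2012.
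\bibitem[CEG01]{CEG01} M.~G. Crandall, L.~C. Evans, and R.~F. Gariepy. Optimal Lipschitz extensions and the infinity Laplacian. \emph{Calc. Var. Partial Differential Equations}, 13:123--139, 2001.
\bibitem[CF19]{CF19} G.~Crasta and I.~Fragal\`a. Rigidity results for variational infinity ground states. \emph{Indiana Univ. Math. J.}, 68, 2019.
\bibitem[CGW07]{CGW07} M.~G. Crandall, G.~Gunnarsson, and P.~Wang. Uniqueness of $\infty$-harmonic functions and the eikonal equation. \emph{Comm. Partial Differential Equations}, 32:1587--1615, 2007.
\bibitem[CIL92]{CIL92} M.~G. Crandall, H.~Ishii, and P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.}, 27:1--67, 1992.
\bibitem[FIN99]{FIN99} N.~Fukagai, M.~Ito, and K.~Narukawa. Limit as $p\to\infty$ of $p$-Laplace eigenvalue problems and $L^\infty$-inequality of the Poincar\'e type. \emph{Differential Integral Equations}, 12:183--206, 1999.
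\bibitem[HSY13]{HSY13} R.~Hynd, C.~K. Smart, and Y.~Yu. Nonuniqueness of infinity ground states. \emph{Calc. Var. Partial Differential Equations}, 48:545--554, 2013.
\bibitem[Jen93]{Jen93} R.~Jensen. Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient. \emph{Arch. Rational Mech. Anal.}, 123:51--74, 1993.
\bibitem[JLM99]{JLM99} P.~Juutinen, P.~Lindqvist, and J.~J. Manfredi. The $\infty$-eigenvalue problem. \emph{Arch. Ration. Mech. Anal.}, 148:89--105, 1999.
\bibitem[Juu07]{Juu07} P.~Juutinen. Principal eigenvalue of a very badly degenerate operator and applications. \emph{J. Differential Equations}, 236:532--550, 2007.
\bibitem[LL23]{LL23} E.~Lindgren and P.~Lindqvist. On $\infty$-ground states in the plane. \emph{Math. Res. Lett.}, 30, 2023.
\bibitem[LLPSU99]{LLPSU99} A.~J. Lazarus, D.~E. Loeb, J.~G. Propp, W.~R. Stromquist, and D.~H. Ullman. Combinatorial games under auction play. \emph{Games Econom. Behav.}, 27:229--264, 1999.
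\bibitem[LN12]{LN12} B.~Lemmens and R.~Nussbaum. \emph{Nonlinear Perron-Frobenius Theory}. Cambridge University Press, 2012.
\bibitem[Nus88]{Nus88} R.~D. Nussbaum. Hilbert's projective metric and iterated nonlinear maps. \emph{Mem. Amer. Math. Soc.}, 75(391), 1988.
\bibitem[PSSW09]{PSSW09} Y.~Peres, O.~Schramm, S.~Sheffield, and D.~B. Wilson. Tug-of-war and the infinity Laplacian. \emph{J. Amer. Math. Soc.}, 22:167--210, 2009.
\bibitem[Yu07]{Yu07} Y.~Yu. Some properties of the ground states of the infinity Laplacian. \emph{Indiana Univ. Math. J.}, 56:947--964, 2007.
\end{thebibliography}
\end{document}
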